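\documentclass[11pt,letterpaper]{article}
\usepackage[linesnumbered,boxruled,vlined]{algorithm2e}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,cite,enumitem}
\setlist{itemsep=2pt, topsep=4pt, parsep=0pt}
\setlist[enumerate]{label=(\arabic*)}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\SetKwProg{Proc}{Procedure}{}{}

\title{Fully Dynamic Exact Distances in Directed Graphs\\ with Almost-Linear Update Time}
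\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{fully dynamic distance} problem, a directed graph with $n$ vertices and at most $m$ edges undergoes updates, each of which replaces the edges incident to one vertex, and we must answer exact distance queries between updates.
For the easier problem of reachability, Roditty and Zwick [STOC'04] achieved near-linear amortized update time with $O(n)$ query time.
Nothing comparable has been known for distances unless the graph is dense.
On sparse graphs, the best update time compatible with truly sublinear queries has been $\Ot(m\sqrt n)$,\footnote{We write $\Ot(\cdot)$ for bounds that hold up to a factor of $(\log n)^{O(1)}$.} amortized and for unweighted graphs only [Roditty and Zwick, ESA'04].
For weighted graphs, Karczmarz and Sankowski [ICALP'23] obtained $\Ot(mn^{4/5})$ update time with $\Ot(n^{4/5})$ query time.

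We give a randomized combinatorial data structure for directed graphs with polynomially bounded integer weights that has $m^{1+o(1)}$ \emph{worst-case} update time and $\Ot(n)$ query time.
More generally, for every $1 \le t \le n$, it achieves $mn^{1+o(1)}/t$ update time with $\Ot(t)$ query time.
Its answers are exact with high probability, even against an adaptive adversary.
Under the combinatorial BMM conjecture, almost-linear update time is optimal for combinatorial data structures whose queries are polynomially faster than a graph search.

Our approach resembles the recent replacement paths algorithm of Harada and Izumi, in which distances involving landmarks are treated as further states of the problem being solved instead of being supplied by a separate computation.
In the dynamic setting, it is such a separate computation that causes the $m\sqrt n$ barrier.
We remove it by maintaining the distances of landmarks of all scales in the same way as those of the sources.
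For this to work, we separate near paths from far paths by vertex costs that grow with congestion, and we evaluate the near states by $O(\log n)$ runs of Dijkstra's algorithm on an auxiliary graph.
\end{abstract}

\section{Introduction}
\subsection{Background and Our Result}

A fully dynamic distance oracle maintains a weighted directed graph $G=(V,E)$ under insertions and deletions, and reports the distance between two given vertices on demand.
We use the standard model of \emph{vertex updates}, in which one update replaces all the edges incident to a chosen vertex.
Edge updates are a special case.
We write $n=|V|$, and $m \ge n$ denotes an upper bound on the number of edges at all times.
It is convenient to state the problem with a set of sources, so that the usual all-pairs problem is the case $S=V$.

\medskip
\noindent\fbox{\parbox{0.975\linewidth}{
\textbf{Fully Dynamic Distance Problem}

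\textbf{Input:} A weighted directed graph $G=(V,E)$ and a set $S\subseteq V$ with $|S|=\sigma$.

\textbf{Update:} Given a vertex $z$ and a list of weighted edges incident to $z$, replace the edges incident to $z$ by this list.

\textbf{Query:} Given $(s,v)\in S\times V$, return $\dist_G(s,v)$ in the current graph.}}
\medskip

There are two naive solutions.
One recomputes all distances in $\Ot(m\sigma)$ time per update, and the other runs Dijkstra's algorithm in $\Ot(m)$ time per query.
For dense graphs, the algorithm of Demetrescu and Italiano~\cite{DI04,Tho04} is far better than both, since it maintains the entire distance matrix in $\Ot(n^2)$ amortized time.
For sparse graphs, however, this is the cost of recomputation.

Few trade-offs are known in the sparse regime.
In 2004, Roditty and Zwick~\cite{RZ11} obtained $\Ot(m\sqrt n)$ amortized update time and $O(n^{3/4})$ query time for unweighted graphs.
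The first trade-off for weighted graphs came almost twenty years later, when Karczmarz and Sankowski~\cite{KS23} obtained $\Ot(mn^{4/5})$ worst-case update time and $\Ot(n^{4/5})$ query time.
They also sketch a randomized variant with faster updates and slower queries.
To our knowledge, when $m=\Ot(n)$, no data structure with $O(n^{1-\varepsilon})$ query time has been known to support updates polynomially faster than $m\sqrt n$, even on unweighted graphs.

Reachability is much better understood.
Roditty and Zwick gave one data structure with $O(m\sqrt n)$ update time and $O(\sqrt n)$ query time~\cite{RZ08}, and another with $O(m+n\log n)$ update time and $O(n)$ query time~\cite{RZ16}.
Both update bounds are amortized.
Table~\ref{tab:known} collects these results.
They leave open whether exact distances can be maintained as efficiently as reachability, and in particular whether an update can be processed in about the time of a single graph search.

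We answer this question affirmatively, up to subpolynomial factors, for polynomially bounded integer weights.

\begin{table}[t]
\centering
\caption{Combinatorial data structures for fully dynamic directed graphs, with $S=V$. Update times marked with $\dagger$ are amortized, and the others are worst-case. ``Integer'' means polynomially bounded integers.}\label{tab:known}
\begin{tabular}{cccccc}
\toprule
Problem & Weights & Det./Rand. & Update & Query & Reference\\
\midrule
reachability & -- & det. & $O(m\sqrt n)^\dagger$ & $O(\sqrt n)$ & \cite{RZ08}\\
reachability & -- & det. & $O(m+n\log n)^\dagger$ & $O(n)$ & \cite{RZ16}\\
\midrule
distance & real & det. & $\Ot(n^2)^\dagger$ & $O(1)$ & \cite{DI04,Tho04}\\
distance & real & rand. & $\Ot(n^{5/2})$ & $O(1)$ & \cite{Mao24}\\
distance & unweighted & rand. & $\Ot(m\sqrt n)^\dagger$ & $O(n^{3/4})$ & \cite{RZ11}\\
distance & unweighted & det. & $\Ot(mn^{3/4})$ & $\Ot(n^{3/4})$ & \cite{KS23}\\
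distance & real & det. & $\Ot(mn^{4/5})$ & $\Ot(n^{4/5})$ & \cite{KS23}\\
\midrule
distance & integer & rand. & $m^{1+o(1)}$ & $\Ot(n)$ & Theorem~\ref{thm:main}\\
distance & integer & rand. & $mn^{1+o(1)}/t$ & $\Ot(t)$, any $t\le n$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:main}
Consider directed graphs with integer weights of absolute value $n^{O(1)}$ and no negative cycles.
For every $1\le t\le\sigma$, there is a randomized combinatorial data structure for the fully dynamic distance problem with preprocessing time $\Ot(m\sigma)$, query time $\Ot(t)$, and worst-case update time
\[
\frac{m\sigma}{t}\cdot 2^{O(\sqrt{\log n\log\log n})}.
\]
It never underestimates a distance.
For any sequence of polynomially many operations, which may depend on earlier answers, all answers are exact and all time bounds hold with high probability.
\end{theorem}

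The choice $t=\sigma$ gives $m^{1+o(1)}$ update time for any number of sources.
For $S=V$ and the query time of~\cite{RZ11}, the update time drops from $\Ot(m\sqrt n)$ to $mn^{1/4+o(1)}$.
For the query time of~\cite{KS23}, it drops from $\Ot(mn^{4/5})$ to $mn^{1/5+o(1)}$, although the data structure of~\cite{KS23} keeps the advantages of being deterministic and of allowing real weights and negative cycles.

As a worst-case bound, Theorem~\ref{thm:main} appears to be new even for reachability.
The conference version of~\cite{KS23} claimed $\Ot(mn/t)$ worst-case time per edge update and $O(t)$ time per reachability query for every $t\le\sqrt m$.
The full version withdraws this claim for general graphs and proves it for acyclic ones.
Our theorem establishes it up to subpolynomial factors.

Another consequence concerns a fixed set of $k$ pairs whose distances must be reported after every update.
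Karczmarz~\cite{Kar21} solved this problem in $\Ot((m+k)n^{2/3})$ time per update for real weights, and in $\Ot((m+k)\sqrt n)$ time for unweighted graphs.
The next bound shows that $\sqrt m$ pairs cost hardly more than one.

\begin{corollary}\label{cor:pairs}
In the setting of Theorem~\ref{thm:main}, the distances of $k$ fixed pairs can be maintained explicitly in $\bigl(m+\sqrt{mk\min\{k,n\}}\bigr)\,n^{o(1)}$ worst-case time per update.
\end{corollary}

The limits of further improvement follow from routine reductions.
Recall that the combinatorial BMM conjecture rules out truly subcubic combinatorial algorithms for Boolean matrix multiplication or, equivalently~\cite{VWW18}, for triangle detection.

\begin{proposition}\label{prop:lower}
Assume the combinatorial BMM conjecture, and fix $\varepsilon>0$ and $0<\alpha\le1$.
On unweighted graphs with $m=\Theta(n^{1+\alpha})$ and $S=V$, no combinatorial data structure with polynomial preprocessing time has
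\begin{enumerate}
\item update time and query time $O(m^{1-\varepsilon})$, or
\item update time $O((mn/t)^{1-\varepsilon})$ and query time $O(t^{1-\varepsilon})$, where $t=n^{\alpha}$.
\end{enumerate}
\end{proposition}

By (1), our update time for $t=n$ is optimal up to a factor of $n^{o(1)}$ at each of these densities.
By (2), no point of the trade-off can be improved polynomially in both coordinates for all densities at once.

\subsection{Related Work}

\paragraph{Maintaining the distance matrix.}
Worst-case bounds for maintaining all $n^2$ distances were introduced by Thorup~\cite{Tho05} and improved in~\cite{ACK17,PW20,CZ23}, leading to the randomized $\Ot(n^{5/2})$ bound of Mao~\cite{Mao24}.
We borrow several ideas from these works, as detailed in Section~\ref{sec:outline}.
Since one update may change every entry of the matrix, no algorithm of this kind can have subquadratic update time.

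\paragraph{Algebraic data structures.}
For edge updates and small integer weights, fast matrix multiplication gives subquadratic update and query times~\cite{San05}.
Recently, van den Brand, Karczmarz, and Patel~\cite{BKP26} achieved $O(n^{1.58})$ time for both operations on unweighted directed graphs.
The query time in their trade-off is at least linear in $n$, so it does not improve on Dijkstra's algorithm when $m=\Ot(n)$.

\paragraph{Replacement paths.}
The static problem of computing the distances from $\sigma$ sources under every single edge failure can be solved in $\Ot(m\sqrt{\sigma n}+\sigma n^2)$ time on unweighted graphs.
This is due to Gupta, Jain, and Modi~\cite{GJM20} in the undirected case and to Harada and Izumi~\cite{HI26} in the directed case.
Neither paper considers sequences of updates.

\subsection{Technical Outline}\label{sec:outline}

\paragraph{Outline of Algorithm \textsf{HI}.}
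The algorithm of Harada and Izumi~\cite{HI26}, which we call \textsf{HI}, computes a value for each \emph{state}, that is, for each pair of a terminal and a failed edge.
A \emph{near} state is evaluated from the last edge of its path.
A \emph{far} state is evaluated by splitting its path at a landmark, taken from the multiscale samples of~\cite{GJM20}.
In~\cite{GJM20}, the replacement distances to the landmarks come from a separate and complicated procedure.
The observation behind \textsf{HI} is that they are themselves values of states.
Both rules are therefore recurrences on one set of states, and Dijkstra's algorithm solves them on an auxiliary graph into which the distances unaffected by the failure enter through base edges.

\paragraph{The $m\sqrt n$ barrier.}
The known dynamic oracles for sparse graphs also split paths at special vertices, and they too obtain the distances of these vertices separately.
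In~\cite{KS23}, Dijkstra's algorithm is run after each update from every special vertex, including every recently updated one.
If the oracle is rebuilt once in $t$ updates, this costs at least $mt+mn/t$ per update.
In~\cite{RZ11}, an updated vertex receives a decremental tree of depth $h$, and longer paths are handled by searches from about $n/h$ sampled vertices, at a cost of $mh+mn/h$.
Neither expression can be smaller than $m\sqrt n$.

\paragraph{Our idea.}
Much as in \textsf{HI}, we make the distances of the landmarks ordinary states.
Every source or landmark stores walks to the other vertices, and an update repairs only the walks that it destroys.
This is fast if every vertex lies on few stored walks.
For $t=n$, we need the walks through any one vertex to be repairable in about $m$ time, although about $n$ roots store walks.
Three steps achieve this.
\begin{enumerate}
\item \emph{Near and far are defined by costs.}
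We process the roots one at a time while maintaining a cost for each vertex.
A path is near if its total cost is small, and a root only has to compete with near paths.
From time to time, we pick a random new walk and double the costs on it, which spreads the stored walks over the graph.
\item \emph{Far paths are left to the next scale.}
When a cost is doubled, its vertex is sampled with probability proportional to the increase, so every far path contains a sampled vertex.
The sampled vertices are the landmarks of the next scale.
They are processed by the same procedure with fresh costs, and their number halves from one scale to the next.
\item \emph{Near states are evaluated in near-linear time.}
The repair takes place in an auxiliary graph like that of \textsf{HI}.
There we need walks that are no longer than any near path and that still have small cost.
The Bellman--Ford algorithm is too slow for this.
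We show that $O(\log n)$ runs of Dijkstra's algorithm suffice if the cost may exceed its budget by a logarithmic factor.
\end{enumerate}
Each generation of repairs increases the congestion by a polylogarithmic factor.
We therefore process the updates in nested batches, so that fewer than $\sqrt{\log n}$ generations, up to rounding, are ever built on top of each other.

Several ingredients come from earlier work.
Hitting long paths by sampling goes back to Ullman and Yannakakis~\cite{UY91}.
Bounding the congestion of stored paths, and handing the congested vertices to a further layer, are ideas of Probst Gutenberg and Wulff-Nilsen~\cite{PW20}.
Repairing destroyed paths by Dijkstra's algorithm appears in~\cite{ACK17}, weighting congestion by degrees in~\cite{Kar21,KS23}, and estimating congestion by sampling in~\cite{Mao24}.
In these works a congested vertex is removed outright, and the number of removed vertices is proportional to the number of hops of the stored paths.
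Steps (1) and (2) avoid this factor by using exponential costs, as in online routing~\cite{AAFPW97}.
Step (3) combines scaling~\cite{Gab85} and Lagrangian relaxation~\cite{HZ80} with a truncation of labels that resembles the battery constraint in electric vehicle routing~\cite{EFS11}.

\section{Preliminaries}

\subsection{Notation}
Let $G_j$ be the graph after the $j$-th update, so that $G_0$ is the input.
Until the proof of Theorem~\ref{thm:main}, we assume that the weights lie in $\{0,\dots,W\}$ with $1\le W\le n^{O(1)}$, and that the polynomially long sequence of updates is fixed in advance.

Paths are simple, whereas walks may repeat vertices.
The length of a walk $\pi$ is denoted by $w(\pi)$, and $P[x,y]$ is the part of a path $P$ from $x$ to $y$.
Given vertex costs $c$, the \emph{cost} $c(\pi)$ is the sum of $c(z)$ over the distinct vertices $z$ of $\pi$.
A \emph{segment} of a rooted forest is the path from a vertex to one of its descendants, possibly itself.

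For every time $j$ and every $(s,v)\in S\times V$ such that $s$ reaches $v$ in $G_j$, fix a shortest $s$--$v$ path of $G_j$.
Let $\cP$ be the set of all these paths, regarded as vertex sequences.
It has polynomial size and is used only in the analysis.

Logarithms are binary, and $n$ is assumed to be sufficiently large.
We use the parameters
\[
R=\bigl\lceil\log((n+1)^2W)\bigr\rceil+2,\quad
\gamma=C\log n,\quad
\mu=48\gamma R,\quad
\Lambda=100\gamma^2\mu,\quad
B=\Bigl\lceil\sqrt{\log n/\log\log n}\,\Bigr\rceil,
\]
all of which are $\Ot(1)$.
Here $C$ is a large constant, and in particular $\gamma\ge\log(16Rn)$.
An event holds \emph{with high probability} if it fails with probability at most $n^{O(1)}e^{-\gamma}$, where the exponent of $n$ does not depend on $C$.

\subsection{Short Walks of Small Cost}
The following lemma is our replacement for the Bellman--Ford algorithm.
It relaxes the constraint on the cost and makes no error in the length.

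\begin{lemma}\label{lem:cheap}
Let $H$ be a directed graph with $N\le n+1$ vertices, $M$ edges, and lengths in $\{0,\dots,(n+1)W\}$.
Let $o$ be a vertex without incoming edges, let $h\le n^{O(1)}$ be a positive integer, and let $c\colon V(H)\to\{0,\dots,h\}$ satisfy $c(o)=0$.
In $\Ot(N+M)$ time, one can compute $R$ forests in $H$ and, for some of the vertices $v$, an $o$--$v$ walk $\pi_v$ given by $R$ segments of these forests, such that
\begin{enumerate}
\item $c(\pi_v)\le3Rh$, and
\item for every $o$--$v$ path $Q$ with $c(Q)\le h$, the walk $\pi_v$ exists and $w(\pi_v)\le w(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a path \emph{cheap} if it starts at $o$ and has cost at most $h$.
Every prefix of a cheap path is cheap.
Compute a tree $T_0$ of minimum-cost paths from $o$ by Dijkstra's algorithm, and delete all vertices that no cheap path reaches.
All cheap paths survive.

Let $\Delta_i=2^{R-2-i}$.
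For $i=0,\dots,R-1$ and every remaining vertex $v$, we construct an $o$--$v$ walk $\pi^i_v$ that consists of $i+1$ segments, has cost at most $3(i+1)h$, and whose length $d_i(v)$ satisfies
\begin{equation}\label{eq:error}
d_i(v)\le w(Q)+\Delta_i\qquad\text{for every cheap path $Q$ ending at $v$.}
\end{equation}
Since $\Delta_{R-1}=1/2$ and lengths are integers, the walks $\pi_v=\pi_v^{R-1}$ prove the lemma.
For $i=0$, we take the paths of $T_0$, whose lengths are at most $(n+1)^2W\le\Delta_0$.

Suppose that stage $i\le R-2$ is complete, and let $\lambda=\Delta_i/(2h)$.
Run Dijkstra's algorithm in which every vertex $y$ starts with the key $\ell(y)=d_i(y)$ and without a parent.
When $x$ is extracted, each edge $(x,y)$ offers $y$ the key
\begin{equation}\label{eq:offer}
\max\bigl\{\ell(x)+w(x,y)+\lambda c(y),\ d_i(y)-\Delta_i\bigr\}.
\end{equation}
If the offer is smaller than $\ell(y)$, it replaces $\ell(y)$ and $x$ becomes the parent of $y$.
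An offer is never smaller than $\ell(x)$, so keys are extracted in nondecreasing order and do not change after extraction.
The parent pointers form a forest $T_{i+1}$, and the final keys have the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every edge $(x,y)$, the key $\ell(y)$ is at most \eqref{eq:offer}.
\item Every vertex has $\ell(y)\ge d_i(y)-\Delta_i$, and every root has $\ell(y)=d_i(y)$.
\item If $x$ is the parent of $y$, then $\ell(y)\ge\ell(x)+w(x,y)+\lambda c(y)$.
\end{enumerate}

Let $Q$ be a cheap path ending at $v$.
We claim that $\ell(y)\le w(Q[o,y])+\lambda c(Q[o,y])$ for every $y$ on $Q$.
This holds for $y=o$ because $\ell(o)=0$.
For a later vertex $y$, apply (a) to the edge of $Q$ entering $y$.
The first term of \eqref{eq:offer} obeys the claimed bound by induction, and the second is at most $w(Q[o,y])$ by \eqref{eq:error}.
In particular,
\begin{equation}\label{eq:key}
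\ell(v)\le w(Q)+\lambda h=w(Q)+\Delta_{i+1}.
\end{equation}

It remains to find a walk of small cost whose length is at most $\ell(v)$.
For an ancestor $a$ of $v$, let $\kappa(a)$ be the cost of the segment $T_{i+1}[a,v]$ without its first vertex.
Let $a$ be the ancestor closest to $v$ with $\kappa(a)\ge2h$, or the root of the tree of $v$ if there is none.
As each vertex costs at most $h$, we have $\kappa(a)\le3h$.
Define $\pi_v^{i+1}$ as $\pi_a^i$ followed by $T_{i+1}[a,v]$.
Its cost is at most $3(i+2)h$, and (c) gives
\[
d_{i+1}(v)\le d_i(a)+\ell(v)-\ell(a)-\lambda\kappa(a).
\]
If $a$ is a root, then $d_i(a)=\ell(a)$.
Otherwise, $d_i(a)-\ell(a)\le\Delta_i=2h\lambda\le\lambda\kappa(a)$ by (b).
In both cases $d_{i+1}(v)\le\ell(v)$, and \eqref{eq:key} yields \eqref{eq:error} for $i+1$.

Each stage consists of one run of Dijkstra's algorithm and one depth-first traversal of the forest, during which $a$ is found by binary search on the stack.
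All keys are polynomially bounded multiples of $1/(2h)$.
Hence the $R$ stages take $\Ot(N+M)$ time.
\end{proof}

\subsection{States and Versions}
A \emph{search} $U$ has a root $r_U\in V$, a birth time $b_U$, and a fixed graph $G_U$.
This graph is $G_{b_U}$ for a \emph{forward} search and the reverse of $G_{b_U}$ for a \emph{backward} search.
At time $j$, a vertex is \emph{stale} for $U$ if it was updated at some time in $(b_U,j]$.
A walk of $G_U$ without stale vertices is thus a walk of $G_j$, or of its reverse, with the same length.

A \emph{state} is a pair $(U,v)$ with $v\in V$.
Its \emph{volume} is one plus the indegree of $v$ in $G_U$, so the states of one search have total volume at most $2m$.
A \emph{record} of the state is either empty or an $r_U$--$v$ walk in $G_U$ of length at most $nW$, and it has the same volume as the state.
We write $\delta(U,v)$ for the length of the current record, which is $\infty$ if the record is empty.

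Every source $s$ has a forward search $U_s$ rooted at $s$.
A \emph{landmark} is a vertex $r$ together with a forward search $U_r^+$ and a backward search $U_r^-$ rooted at $r$.
A vertex may be made a landmark several times, in which case the copies are counted separately.

\begin{definition}[serving and covering]
A search $U$ \emph{serves} a path $Q$ if $Q$ is a path of $G_U$ that starts at $r_U$, contains no stale vertex, and satisfies $\delta(U,x)\le w(Q[r_U,x])$ for all of its vertices $x$.
An $s$--$v$ path $P\in\cP$ is \emph{covered} if $U_s$ serves $P$, or if there is a landmark $r$ on $P$ such that $U_r^+$ serves $P[r,v]$ and $U_r^-$ serves the reverse of $P[s,r]$.
\end{definition}

The data structure consists of \emph{versions}.
A version has a time, a set of searches, and a current record for each of their states.
It is either built from scratch or derived from a parent version, and it is never modified once complete.
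A derived version stores only its new searches, the records that it writes, and a pointer to its parent.
We call the sequence formed by a version and its ancestors its \emph{chain}.
A chain will have at most $B+1$ members, so a current record can be looked up in $\Ot(1)$ time.

\begin{definition}[load]
The \emph{load} of a vertex $z$ in a version is the total volume of the records containing $z$ that were written anywhere in its chain, including those overwritten later.
\end{definition}

\section{Our Algorithm}
We first explain how to repair one search, then how to process many searches without congesting any vertex, and finally how to build and schedule the versions.
Vertex costs are positive integers throughout.
With respect to the current costs, a walk is \emph{near} if its cost is at most $2n$, and \emph{far} otherwise.

\paragraph{The Construction of Auxiliary Graphs.}
The procedure $\textsc{Repair}(U,X,c)$ writes new records for the states $(U,x)$ with $x\in X$, given costs $c$.
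It uses an auxiliary graph $H$ whose vertices are
\begin{enumerate}
\item a super source $o$ of cost $0$, and
\item every $x\in X$ that is not stale for $U$ and has $c(x)\le2n$.
\end{enumerate}
The edges entering a vertex $y\ne o$ of $H$ are of two types.
\begin{enumerate}
\item State edge: every edge $(x,y)$ of $G_U$ with $x\in V(H)$, with its own length.
\item Base edge: if $y=r_U$, an edge $(o,y)$ of length $0$, which stands for the one-vertex walk $r_U$.
If $y\neq r_U$, an edge $(o,y)$ whose length is the minimum of $\delta(U,u)+w(u,y)$ over the edges $(u,y)$ of $G_U$ with $u\notin X$, provided that this is finite.
It stands for the record of a minimizing $u$ followed by $(u,y)$.
\end{enumerate}
We apply Lemma~\ref{lem:cheap} to $H$ with $h=2n$.
The new record of $(U,x)$ is $\pi_x$ with its first edge replaced by the walk for which that edge stands.
If $\pi_x$ does not exist or is longer than $nW$, the record is empty.

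\begin{lemma}\label{lem:repair}
The procedure $\textsc{Repair}(U,X,c)$ has the following properties.
\begin{enumerate}
\item If the records of $U$ outside $X$ contain no stale vertex, then neither do the new records.
\item If the nonempty records of $U$ outside $X$ are near, then every new record has cost at most $8Rn$.
\item Let $Q$ be a near path of $G_U$ that starts at $r_U$ and has no stale vertex.
If $\delta(U,x)\le w(Q[r_U,x])$ for all vertices $x\notin X$ of $Q$, then $U$ serves $Q$ after the call.
\end{enumerate}
\end{lemma}

\begin{proof}
A new record consists of at most one old record of a state outside $X$, followed by vertices of $H$ whose total cost is at most $6Rn$.
This gives (1), and also (2) because $2n+6Rn\le8Rn$.

For (3), let $x\in X$ lie on $Q$, and let $Q[y,x]$ be the longest subpath ending at $x$ that lies in $X$.
All its vertices belong to $H$.
Either $y=r_U$, or the predecessor $u$ of $y$ on $Q$ is outside $X$ and has $\delta(U,u)\le w(Q[r_U,u])$.
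In both cases, $H$ has a base edge $(o,y)$ of length at most $w(Q[r_U,y])$.
This edge followed by $Q[y,x]$ is a path of $H$ with cost at most $2n$.
By Lemma~\ref{lem:cheap}, we get $w(\pi_x)\le w(Q[r_U,x])\le nW$.
Hence the new record of $(U,x)$ is nonempty and short enough.
\end{proof}

Records can be long, so we store them implicitly.
The construction of a version will call \textsc{Repair} at most once for each search, and the next lemma relies on this.

\begin{lemma}\label{lem:store}
The records can be stored so that the following hold.
\begin{enumerate}
\item $\textsc{Repair}(U,X,c)$ takes $\Ot(1+\vol(X))$ time, where $\vol(X)$ is the total volume of the rewritten states.
\item The vertices of a record can be listed in $\Ot(n)$ time.
\item Given a version, one of its searches $U$, and a vertex $z$, the states of $U$ whose current records contain $z$ can be listed in $\Ot(1+k)$ time.
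Here $k$ is the number of records of $U$ in the chain that contain $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep all the forests produced by Lemma~\ref{lem:cheap}, with preorder numbers, subtree sizes, and depths.
A search has at most $(B+1)R$ forests in a chain.
A new record is stored as its length and a list of segments, namely those of the old record that it extends and $R$ further ones, with $o$ ignored.
The old record was written by a proper ancestor, so each list has at most $(B+1)R$ segments.
This proves (2).

A vertex $z$ of a forest lies on the segment from $a$ to $b$ if and only if $b$ is in the subtree of $z$ and the depth of $a$ is at most that of $z$.
If we represent the segment by the point (preorder number of $b$, depth of $a$), this is a three-sided range condition.
At the end of a call, we build one priority search tree~\cite{McC85} for each forest of $U$, on those segments of the new records that lie in this forest.
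Such a tree is built in near-linear time, and it answers a three-sided query in logarithmic time plus constant time per reported point.
Since $H$ is constructed by scanning the edges entering $X$, we obtain (1).

For (3), we query the at most $(B+1)^2R$ trees of $U$ in the chain and discard the records that are not current.
Each record is reported at most $(B+1)R$ times.
\end{proof}

\paragraph{The Sampling of Landmarks.}
Algorithm~\ref{alg:pass} processes a list $\cU$ of searches.
Its other arguments are a set $F$ of updated vertices and a threshold $\theta\ge2m$.
It groups the records that it writes into \emph{rounds} of volume about $\theta$, and it changes the costs only at the end of a round.
The returned set $Y$ will be turned into landmarks.
Note that an old record is rewritten not only if it meets $F$, but also if it meets the part of $Y$ sampled so far.
This ensures that the old records used in base edges are near.

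\begin{algorithm}[ht]
\caption{$\textsc{Pass}(\cU,F,\theta)$}\label{alg:pass}
Set $c(z)\gets1$ for all $z\in V$, set $Y\gets\emptyset$, and start a round\;
\For{each search $U\in\cU$}{
  \leIf{$U$ is new}{$X\gets V$}{$X\gets\{v:\text{the record of $(U,v)$ meets }F\cup Y\}$}
  Call $\textsc{Repair}(U,X,c)$, and add the new records to the round\;
  \If{the volume of the round is at least $\theta$}{
    Draw one record of the round with probability proportional to its volume\;
    \For{each distinct vertex $z$ of this record (none if it is empty)}{
      Add $z$ to $Y$ with probability $\min\{1,\gamma c(z)/n\}$\;
      $c(z)\gets2c(z)$\;
    }
    Start a new round\;
  }
}
\Return{$Y$}\;
\end{algorithm}

\begin{lemma}\label{lem:pass}
Consider a pass over polynomially many searches, and let $A$ be the total volume of the records that it writes.
With high probability, the following hold.
\begin{enumerate}
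\item Every path of $\cP$ that avoids the returned set $Y$ is near throughout the pass.
\item $|Y|\le\mu A/\theta$.
\item For every vertex $z$, the written records that contain $z$ have total volume at most $9\gamma\theta$.
\end{enumerate}
Apart from finding the sets $X$ of old searches, the pass takes $\Ot(n+|\cU|+A)$ time.
\end{lemma}

\begin{proof}
Let $Z\subseteq V$ be a set determined before the pass, and consider
\[
\Phi=\mathbf{1}[Z\cap Y=\emptyset]\cdot\exp\bigl(\gamma\,(c(Z)-|Z|)/n\bigr).
\]
Initially $\Phi=1$.
When the cost of some $z\in Z$ is doubled, the second factor is multiplied by $e^x$, where $x=\gamma c(z)/n$.
If the first factor is $1$, it remains $1$ with probability $\max\{0,1-x\}\le e^{-x}$.
Thus $\Phi$ is a nonnegative supermartingale, and by the maximal inequality it ever reaches $e^\gamma$ with probability at most $e^{-\gamma}$.
If it does not, then $c(Z)\le|Z|+n\le2n$ holds as long as $Z$ avoids $Y$.
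We apply this to the vertex sets of all paths in $\cP$ and of all records that are current when the pass starts.
The paths give (1).
The records give the hypothesis of Lemma~\ref{lem:repair}(2) in every call of \textsc{Repair}.
As costs are constant within a round, every drawn record then has cost at most $8Rn$ at the time it is drawn.

A drawn record of cost at most $8Rn$ adds at most $8\gamma R=\mu/6$ vertices to $Y$ in expectation.
By Chernoff's bound, it adds more than $\mu$ with probability at most $2^{-\mu}\le e^{-\gamma}$.
We take a union bound over the at most $|\cU|$ draws.
Each draw ends a round of volume at least $\theta$, so the number of draws is also at most $A/\theta$, which proves (2).

For (3), fix $z$.
Let $I_i$ indicate that the $i$-th drawn record contains $z$, and let $p_i$ be the probability of this event given everything before the draw.
We have $\mathbb{E}[e^{-I_i}\mid\text{past}]=1-(1-1/e)p_i\le e^{-p_i/2}$.
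Hence $\exp(\sum_i(p_i/2-I_i))$ is a supermartingale, and
\[
\sum_ip_i\le2\gamma+2\sum_iI_i
\]
holds with probability at least $1-e^{-\gamma}$.
The cost of $z$ is doubled only while it is at most $8Rn$, so $\sum_iI_i\le\log(16Rn)\le\gamma$ and $\sum_ip_i\le4\gamma$.
A completed round has volume less than $\theta+2m\le2\theta$, so the records of round $i$ that contain $z$ have volume at most $2\theta p_i$.
The last, incomplete round has volume less than $\theta$.
The total is at most $8\gamma\theta+\theta\le9\gamma\theta$.

The time bound follows from Lemma~\ref{lem:store}.
The $\Ot(n)$ time spent on a drawn record is charged to the volume of its round, which is at least $\theta\ge n$.
\end{proof}

\paragraph{Algorithm and Analysis.}
Algorithm~\ref{alg:version} constructs the versions.
The procedure \textsc{Insert} creates the multiscale landmarks $\cL_0,\cL_1,\dots$, and each scale takes care of the paths that were far for the previous one.
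The procedure \textsc{Build} creates a version of level $0$, and \textsc{Advance} derives a version of level $d+1$ from one of level $d<B$.
We set
\[
\tau_d=\Lambda^{d+1}\cdot m\sigma/t ,
\]
which will bound the loads at level $d$.
Since $t\le\sigma$, we have $\tau_d\ge m$, and all the thresholds used below are at least $2m$.

\begin{algorithm}[ht]
\caption{Construction of a version for time $j$}\label{alg:version}
\Proc{$\textsc{Insert}(\cL_0,j)$}{
  \For{$k=0,1,2,\dots$ as long as $\cL_k\ne\emptyset$}{
    Make each $r\in\cL_k$ a landmark, with two new searches born at time $j$\;
    $\cL_{k+1}\gets\textsc{Pass}(\text{these }2|\cL_k|\text{ searches},\ \emptyset,\ 8\mu m)$\;
  }
}
\Proc{$\textsc{Build}(j)$}{
  Create a new search $U_s$ born at time $j$ for each $s\in S$\;
  $Y\gets\textsc{Pass}(\text{these }\sigma\text{ searches},\ \emptyset,\ 2\mu m\sigma/t)$\;
  $\textsc{Insert}(Y,j)$\;
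}
\Proc{$\textsc{Advance}(\cV,j)$, where $\cV$ has level $d$ and time $j'<j$}{
  Start a child of $\cV$, and let $F$ be the set of vertices updated during $(j',j]$\;
  $Y\gets\textsc{Pass}(\text{all searches of }\cV,\ F,\ 2\mu\tau_d)$\;
  $\textsc{Insert}(F\cup Y,j)$\;
}
\end{algorithm}

A query $(s,v)$ at time $j$ uses a version for time $j$ and returns
\begin{equation}\label{eq:query}
\min\Bigl\{\delta(U_s,v),\ \min_{\text{landmarks }r}\bigl(\delta(U_r^-,s)+\delta(U_r^+,v)\bigr)\Bigr\}.
\end{equation}
In the next three lemmas, we assume that the conclusions of Lemma~\ref{lem:pass} hold for every pass involved.

\begin{lemma}\label{lem:insert}
The call $\textsc{Insert}(\cL_0,j)$ creates at most $2|\cL_0|$ landmarks, increases each load by at most $72\gamma^2\mu m$, and takes $\Ot(m|\cL_0|)$ time.
Afterwards, every $P\in\cP$ that is a path of $G_j$ and meets $\cL_0$ is covered.
\end{lemma}

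\begin{proof}
The pass for $\cL_k$ writes records of volume at most $4m|\cL_k|$, so $|\cL_{k+1}|\le|\cL_k|/2$ by Lemma~\ref{lem:pass}(2).
This gives the number of landmarks and the running time.
There are at most $\log n+1\le\gamma$ passes, and by Lemma~\ref{lem:pass}(3) each adds at most $9\gamma\cdot8\mu m$ to a load.

Let $k$ be the largest index such that $P$ meets $\cL_k$, and let $r\in\cL_k$ lie on $P$.
Since $P$ avoids $\cL_{k+1}$, it is near throughout the pass for $\cL_k$, and so are its two parts before and after $r$.
No vertex is stale for a search born at time $j$.
Lemma~\ref{lem:repair}(3) with $X=V$ now shows that the two searches of $r$ serve these parts.
\end{proof}

\begin{lemma}\label{lem:correct}
In a version for time $j$, no current record contains a stale vertex, and every $P\in\cP$ that is a path of $G_j$ is covered.
Consequently, \eqref{eq:query} equals $\dist_{G_j}(s,v)$.
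\end{lemma}

\begin{proof}
We use induction along the chain.
A new search has no stale vertices.
In \textsc{Advance}, only the vertices of $F$ become stale, and every record meeting $F$ is rewritten.
The first claim thus follows from Lemma~\ref{lem:repair}(1), whatever the random choices are.

Let $P\in\cP$ be a path of $G_j$ starting at $s$.
In \textsc{Build}, if $P$ meets $Y$, it is covered by Lemma~\ref{lem:insert}.
Otherwise, $P$ is near throughout the first pass, and $U_s$ serves it by Lemma~\ref{lem:repair}(3).

In \textsc{Advance}, if $P$ meets $F\cup Y$, it is again covered by Lemma~\ref{lem:insert}.
Otherwise, no vertex of $P$ was updated during $(j',j]$, so $P$ is a path of $G_{j'}$ and is covered in the parent.
Let $U$ be one of the searches witnessing this, and let $Q$ be the part of $P$, possibly reversed, that it serves.
Then $Q$ still has no stale vertex, and it is near throughout the first pass because $P$ avoids $Y$.
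The call $\textsc{Repair}(U,X,c)$ leaves the records outside $X$ unchanged.
By Lemma~\ref{lem:repair}(3), $U$ serves $Q$ after the call, so $P$ remains covered.

By the first claim, every finite term of \eqref{eq:query} is the length of an $s$--$v$ walk in $G_j$.
If $s$ reaches $v$, then $\cP$ contains a shortest $s$--$v$ path of $G_j$.
This path is covered, so some term is at most $\dist_{G_j}(s,v)$.
\end{proof}

\begin{lemma}\label{lem:time}
A version of level $d$ has all loads at most $\tau_d$.
If its time is $j$ and its chain starts at time $j_0$, then it has at most $2t+4(j-j_0)$ landmarks.
The procedure \textsc{Build} takes $\Ot(m\sigma)$ time.
If $\cV$ has level $d$, time $j'$, and $K$ searches, then $\textsc{Advance}(\cV,j)$ takes $\Ot((j-j')(\tau_d+K))$ time.
\end{lemma}

\begin{proof}
The first pass of \textsc{Build} has $A\le2m\sigma$, so $|Y|\le t$.
By Lemmas~\ref{lem:pass} and~\ref{lem:insert}, there are at most $2t$ landmarks, the time is $\Ot(m\sigma)$, and each load is at most
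\[
18\gamma\mu m\sigma/t+72\gamma^2\mu m\le\tau_0 .
\]

Now consider \textsc{Advance}, and assume that the loads of $\cV$ are at most $\tau_d$.
The first pass rewrites each state at most once, and only if its record in $\cV$ meets $F\cup Y$.
Therefore $A\le\tau_d(|F|+|Y|)$, and Lemma~\ref{lem:pass}(2) gives
\[
|Y|\le\frac{\mu A}{2\mu\tau_d}\le\frac{|F|+|Y|}{2}.
\]
It follows that $|Y|\le|F|\le j-j'$ and $A\le2(j-j')\tau_d$.
Hence \textsc{Insert} creates at most $4(j-j')$ landmarks in $\Ot((j-j')m)$ time, and each new load is at most
\[
\tau_d+18\gamma\mu\tau_d+72\gamma^2\mu m\le\Lambda\tau_d=\tau_{d+1}.
\]
To find the set $X$ of a search $U$, we apply Lemma~\ref{lem:store}(3) to $\cV$, $U$, and each vertex currently in $F\cup Y$.
For a fixed vertex, these calls take $\Ot(K+\tau_d)$ time over all searches, because every record has volume at least $1$.
There are at most $2(j-j')$ such vertices, which completes the proof.
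\end{proof}

\paragraph{The Proof of Theorem~\ref{thm:main}.}
It remains to schedule the versions.
We use the standard technique of rebuilding in the background, applied at several time scales as in~\cite{PW20,Mao24}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round $t$ down to a power of two, and let $p_d=2^{\lceil(1-d/B)\log t\rceil}$ for $d=0,\dots,B$.
Then $p_0=t$, $p_B=1$, and $1\le p_{d-1}/p_d\le2t^{1/B}$.
For each level $d$ and each multiple $j$ of $p_d$, we define a version $\cV(d,j)$ for time $j$.
The preprocessing runs $\textsc{Build}(0)$, and its result is used as $\cV(d,0)$ for all $d$; this is valid because $\tau_0\le\tau_d$.
For $j>0$, let
\[
\cV(0,j)=\textsc{Build}(j),\qquad
\cV(d,j)=\textsc{Advance}\bigl(\cV(d-1,j'),j\bigr)\quad(d\ge1),
\]
where $j'=\max\{0,(\lfloor j/p_{d-1}\rfloor-1)\,p_{d-1}\}$.
Note that $0<j-j'<2p_{d-1}$.

At update $j$, we copy $G_j$ and the time of the last update of each vertex, in $O(m)$ time.
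The construction of $\cV(d,j)$ refers to this copy, and its work is spread evenly over the updates $j,\dots,j+p_d-1$.
The parent is available when this work starts, because either $j'=0$ or the parent was completed by update $j'+p_{d-1}-1<j$.
In particular, $\cV(B,j)$ is completed within update $j$, and we use it for the queries at time $j$.

Every chain has at most $B+1$ members and spans at most $2\sum_{d<B}p_d\le2Bt$ updates.
By Lemma~\ref{lem:time}, every version has $O(Bt)$ landmarks, so a query takes $\Ot(t)$ time.
It also has only $\sigma+O(Bt)=\Ot(m)$ searches.
At most one version per level is under construction at any time, so the work per update is
\[
\Ot\Bigl(\frac{m\sigma}{t}+\sum_{d=1}^{B}\frac{p_{d-1}}{p_d}\,\tau_{d-1}\Bigr)
=\Ot\Bigl(\frac{m\sigma}{t}\cdot t^{1/B}\Lambda^{B}\Bigr)
=\frac{m\sigma}{t}\cdot2^{O(\sqrt{\log n\log\log n})}.
\]
As long as no pass has failed, there are polynomially many passes, each over polynomially many searches.
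A union bound over the first failure shows that, with high probability, the conclusions of Lemma~\ref{lem:pass} hold for all of them.
The time bounds then hold, and all answers are exact by Lemma~\ref{lem:correct}.
In any event, a finite answer is the length of a walk in the current graph, so it is never too small.

Next, we remove the assumption that the operations are fixed in advance.
Fix the random bits of an adaptive adversary, and consider the sequence of operations that it issues when all answers are correct.
This sequence does not depend on our random bits, so we process it correctly with high probability.
When we do, induction on the operations shows that it is the sequence that the adversary actually issues.

Finally, suppose that the weights lie in $[-W,W]$ and that there are no negative cycles.
A potential $\phi$ is \emph{feasible} if all reduced weights $w(u,v)+\phi(u)-\phi(v)$ are nonnegative.
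The potential $\phi_j(v)=\min_u\dist_{G_j}(u,v)$ gives reduced weights in $\{0,\dots,nW\}$.
We compute $\phi_0$ by the negative-weight single source algorithm of~\cite{BNW22}, which takes $\Ot(m)$ time with high probability for such weights.
Deleting edges preserves feasibility.
After inserting edges incident to one vertex without creating a negative cycle, a feasible potential can be restored in $O(m+n\log n)$ time~\cite[Section~3.1]{Kar21}.
One run of Dijkstra's algorithm from a super source then yields $\phi_j$.
A search born at time $j$ uses the weights reduced by $\phi_j$ for its entire life, with $nW$ in place of $W$.
Reduction shifts the lengths of all walks with the same endpoints by the same amount, so it does not affect which paths a search serves.
We undo this shift in each term of \eqref{eq:query}.
\end{proof}

\paragraph{The Proofs of Corollary~\ref{cor:pairs} and Proposition~\ref{prop:lower}.}
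Both are short.

\begin{proof}[Proof of Corollary~\ref{cor:pairs}]
Let $S$ consist of the first vertices of the pairs, so that $\sigma\le\min\{k,n\}$ and $k\le\sigma n\le\sigma m$.
Apply Theorem~\ref{thm:main} with $t=\min\{\sigma,\lceil\sqrt{m\sigma/k}\,\rceil\}$, and query all pairs after each update.
The time per update is $(m\sigma/t+kt)\,n^{o(1)}\le(m+\sqrt{m\sigma k})\,n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $N=n^a$, where the constant $a\ge1$ is so large that the preprocessing of an empty $n$-vertex graph takes $O(N)$ time.

For (1), we detect a triangle in an $N$-vertex graph.
Choose $q=\Theta(\sqrt m)$ with $2q+2\le n$ and $q^2+2q\le m$, and split the vertices into groups of size at most $q$.
For each triple $(V_1,V_2,V_3)$ of groups, use $O(q)$ updates to create two layers representing $V_2$ and $V_3$, with the edges between these groups directed from the first layer to the second.
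For each $x\in V_1$, use two updates to connect a vertex $s$ to the neighbors of $x$ in the first layer, and the neighbors of $x$ in the second layer to a vertex $v$.
Then $s$ reaches $v$ if and only if $x$ forms a triangle with a vertex of $V_2$ and a vertex of $V_3$.
There are $O(N^3/q^2)$ operations in total.
They would take $O(N^3m^{-\varepsilon})$ time, which is truly subcubic in $N$.

For (2), let $n'=\Theta(n)$ and $t'=\Theta(t)$ satisfy $2n'+t'\le n$ and $2n't'\le m$.
Split a Boolean product of two $N\times N$ matrices into $O(N^3/(n^2t))$ products of an $n'\times t'$ matrix and a $t'\times n'$ matrix.
Each of them is the reachability relation between the outer layers of a three-layer graph.
It is obtained by updating the $t'$ middle vertices and asking $(n')^2$ queries.
Since $mn/t=\Theta(n^2)$, this would take $O(tn^{2-2\varepsilon}+n^2t^{1-\varepsilon})$ time per product, and the total would again be truly subcubic in $N$.
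\end{proof}

\section{Concluding Remarks}
We showed that exact distances in a directed graph with polynomially bounded integer weights can be maintained with $mn^{1+o(1)}/t$ worst-case update time and $\Ot(t)$ query time, for every $t\le n$.
For $t=n$, this matches the reachability data structure of Roditty and Zwick~\cite{RZ16} up to subpolynomial factors, and the update time is conditionally optimal among combinatorial algorithms.
Three questions remain open.
\begin{itemize}
\item \textbf{Real weights and determinism.}
Integrality is needed for the scaling in Lemma~\ref{lem:cheap}.
Randomness is needed mainly to hit far paths that become shortest only after later updates.
Can almost-linear update time be achieved without either of them?
\item \textbf{Polylogarithmic overhead.}
The subpolynomial factor arises because each call of \textsc{Advance} multiplies the load bound by $\Lambda$.
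Is $\Ot(m)$ update time possible with $\Ot(n)$ query time?
\item \textbf{Lower bounds for sparse graphs.}
Proposition~\ref{prop:lower}(2) matches our trade-off only at the density $m=\Theta(nt)$.
When $m=\Ot(n)$, must the product of the update time and the query time be $n^{2-o(1)}$ for every combinatorial data structure with truly sublinear queries?
\end{itemize}

\end{document}
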